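\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Allen--Cahn waves with any number of fronts]
{Traveling waves of the Allen--Cahn equation with any number of fronts and any speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study traveling waves of the balanced Allen--Cahn equation, that is, bounded solutions of
$$\Delta_x u+u_{yy}+cu_y+u(1-u^2)=0,\qquad (x,y)\in\R^N\times\R .$$
For every $N\ge1$, every speed $c>0$ and every $k\ge 1$ we find a solution whose zero set consists of exactly $k$ nested fronts, with tips at prescribed, sufficiently distant heights. In the plane we also describe the ends of all waves with bounded energy on horizontal lines. Such a wave has a finite number $m$ of layers as $y\to+\infty$. They obey a first order Toda system and are located at
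$$x=x_0+\frac1{\sqrt2}\Big(j-\frac{m+1}2\Big)\log y+\gamma_{jm}+o(1),\qquad j=1,\dots,m,$$
with explicit constants $\gamma_{jm}$. Every $m$ occurs at every speed.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The Allen--Cahn equation \cite{ac}
$$
v_t=\Delta v+f(v),\qquad f(v)=v(1-v^2)=-F'(v),\quad F(v)=\tfrac14(1-v^2)^2,
$$
describes the motion of walls between two phases $\pm1$ of equal energy. A traveling wave of speed $c>0$ is a solution $v=u(x,y-ct)$, so that
\begin{equation}\label{tw}
\LL u+f(u)=0\quad\hbox{in }\R^N\times\R,\qquad \LL=\Delta_x+\partial_y^2+c\,\partial_y .
\end{equation}
A flat wall is at rest. Its profile and its energy are
$$
w(x)=\tanh\Big(\frac x{\sqrt2}\Big),\qquad \sigma=\int_\R (w')^2=\frac{2\sqrt2}3 .
$$
Walls that travel must therefore be driven by their curvature or by their mutual attraction.

Chen, Guo, Hamel, Ninomiya and Roquejoffre \cite{cghnr} found, for all $N\ge1$ and $c>0$, an axially symmetric wave with a single front, monotone in $y$. The front is asymptotic to a paraboloid if $N\ge2$ and to a hyperbolic cosine if $N=1$. Gui \cite{gui} proved that in the plane every monotone wave joining the two phases is even; see also the recent preprint \cite{rs} on symmetry and uniqueness. Waves with more than one front were discovered by del Pino, Kowalczyk and Wei \cite{dkw}, who glued two fronts along a highly dilated translating graph of mean curvature flow. Their construction needs $c$ to be small. It also needs $N\ge2$, since the plane contains no entire translating graph. Oscillating waves in channels are obtained in \cite{ccz}.

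For ancient solutions, any number of interfaces is known to occur, both on the line \cite{dg1} and as concentric spheres \cite{dg2}. The purpose of this paper is to settle the corresponding existence problem for traveling waves, with no restriction on the dimension, the speed or the number of fronts. To our knowledge, waves with several nested fronts were not known in the plane, nor in any dimension for speeds that are not small.

In the plane, the positions $\xi_1(y)<\dots<\xi_m(y)$ of the layers will be shown to satisfy, at main order, the Toda system
\begin{equation}\label{toda}
c\,\xi_j'=\beta\big(e^{-\sqrt2(\xi_j-\xi_{j-1})}-e^{-\sqrt2(\xi_{j+1}-\xi_j)}\big),\qquad \beta=\frac{16}\sigma=12\sqrt2,
\end{equation}
where $\xi_0=-\infty$ and $\xi_{m+1}=+\infty$. With $t=-y/c$ this is the interaction law of \cite{cp,fh}. As in \cite{dg1}, it has the explicit solution
\begin{equation}\label{xi0}
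\xi_j^0(y)=\frac1{\sqrt2}\Big(j-\frac{m+1}2\Big)\log y+\gamma_{jm},
\end{equation}
where
$$
\gamma_{j+1,m}-\gamma_{jm}=\frac1{\sqrt2}\log\frac{48}{c\,j(m-j)},\qquad \sum_{j=1}^m\gamma_{jm}=0 .
$$

By a \emph{wave} we mean a solution of \eqref{tw} with $|u|\le1$, which is required to be radial in $x$ if $N\ge2$. We write $u=u(r,y)$, with $r=x\in\R$ if $N=1$ and $r=|x|$ if $N\ge2$. A wave \emph{has $m$ layers} as $y\to+\infty$ (or as $y\to-\infty$) if in this limit the zeros of $u(\cdot,y)$ are $m$ smooth functions $\xi_1<\dots<\xi_m$, the gaps $\xi_{j+1}-\xi_j$ tend to infinity, $\xi_1\to\infty$ if $N\ge2$, and
\begin{equation}\label{z}
\sup_r\,(|u-z|+|u_y|)\to0,\qquad z=\pm\Big(\sum_{j=1}^m(-1)^{j-1}w(r-\xi_j)-\frac{1+(-1)^m}2\Big).
\end{equation}
Our main result is the following.

\begin{theorem}\label{t1}
Let $N\ge1$, $c>0$ and $k\ge1$. There is $\ell>0$ such that, whenever $y_1<\dots<y_k$ and $y_{j+1}-y_j\ge\ell$, there is an axially symmetric wave $u$ with the following properties.

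{\rm(i)} Zero is a regular value of $u$. The set $\{u=0\}$ is the union of $k$ disjoint, nested hypersurfaces of revolution $\Sigma_1,\dots,\Sigma_k$, each diffeomorphic to $\R^N$, and $\Sigma_j$ meets the axis exactly at $(0,y_j)$.

{\rm(ii)} If $N\ge2$, then $u$ has $k$ layers as $y\to+\infty$, and $\xi_j(y)^2/y\to 2(N-1)/c$.

{\rm(iii)} If $N=1$, then $u$ has $m=2k$ layers as $y\to+\infty$, and $\xi_j-\xi_j^0\to0$.
\end{theorem}

In the plane no symmetry is needed. We say that a planar wave has \emph{finite energy} if $\sup_y\int_\R(\frac12|\nabla u|^2+F(u))\,dx<\infty$.

\begin{theorem}\label{t2}
Let $N=1$ and $c>0$.

{\rm(i)} Every wave of finite energy has a finite number $m$ of layers as $y\to+\infty$, and $\xi_j=x_0+\xi_j^0+o(1)$ for some $x_0\in\R$. As $y\to-\infty$ it has no layer if $m$ is even, and one layer if $m$ is odd.

{\rm(ii)} Given $m\ge1$ and $m$ sufficiently distant points on the line $y=0$, there is a wave of finite energy that vanishes at these points and has exactly $m$ layers as $y\to+\infty$. For $m\ge3$ the points can be chosen so that $|u|$ has no vertical axis of symmetry.
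\end{theorem}

We do not address uniqueness or stability, and for $N\ge2$ we do not determine the rate at which the gaps grow.

When $c$ is not small, the curvature of a tip is comparable to the inverse width of the wall, and a perturbation from mean curvature flow is not available. We obtain a solution with prescribed zeros from the Borsuk--Ulam theorem instead. A monotonicity formula bounds its number of layers from above, while each prescribed tip creates at least one layer. The two bounds match, and this determines the zero set. The reduction to the equation of motion of the layers is carried out afterwards, on the actual solution.

\section{The approximating problem}

We set $n=N-1$, $a=n/c$ and
$$
e=\tfrac12|\nabla u|^2+F(u),\qquad h=e-u_y^2,\qquad \tau=e-u_r^2,\qquad \Gamma=\Gamma(u)=\{|u|\le\tfrac9{10}\}.
$$
Multiplying \eqref{tw} by $u_y$ and by $u_r$ gives
\begin{equation}\label{stress}
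\begin{aligned}
\partial_yh-\partial_r(u_ru_y)&=u_y\big(cu_y+\tfrac nr u_r\big),\\
\partial_r\tau-\partial_y(u_ru_y)&=u_r\big(cu_y+\tfrac nr u_r\big).
\end{aligned}
\end{equation}
All derivatives of a wave are bounded by constants depending on $N$ and $c$. Limits of waves are taken in $C^2_{loc}$, along subsequences. We record two standard facts.

The first is Modica's inequality \cite{mo}:
\begin{equation}\label{modica}
\tfrac12|\nabla u|^2\le F(u),\qquad\hbox{that is,}\qquad h\ge u_r^2 .
\end{equation}
The drift does not affect its proof. Indeed, $P=\frac12|\nabla u|^2-F(u)$ satisfies
$$\LL P=|D^2u|^2-f(u)^2\ge-2f(u)\,\nabla u\cdot\nabla P/|\nabla u|^2\qquad\hbox{where } P>0.$$
If $\sup P>0$, a limit of translates attains the supremum. For this limit $P$ is constant, so $|\nabla u|$ is bounded away from zero, which is impossible for a bounded function.

The second is exponential decay. Comparison with a sum of hyperbolic cosines gives $\gamma_0>0$ such that
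\begin{equation}\label{mp}
\LL\omega\ge\omega\ \hbox{ in } B_K(p)\cap\{\omega>0\}\quad\Longrightarrow\quad \omega(p)\le Ce^{-\gamma_0K}\sup_{B_K(p)}\omega^+ .
\end{equation}
This applies to $1-|u|$ outside $\Gamma$. Hence
\begin{equation}\label{decay}
1-|u|+|\nabla u|+|D^2u|\le Ce^{-\gamma_0\dist(\cdot,\Gamma)} .
\end{equation}
By \eqref{modica}, $e\le2F(u)$ and the values of $F(u)$ on a unit ball are comparable. Thus
\begin{equation}\label{mean}
e(p)\le C\int_{B_1(p)}e,\qquad e(p)\le Ce^{-\gamma_0K}\int_{B_K(p)}e\quad\hbox{if }\dist(p,\Gamma)\ge K\ge1 .
\end{equation}
In \eqref{mean} the balls lie in the $(r,y)$-plane, at distance at least one from the axis if $N\ge2$.

For $R\ge1$ we define
$$
H_R(y)=\int\varphi\Big(\frac rR\Big)\Big(h-\frac aRu_ru_y\Big)dr,\qquad
\varphi(t)=\begin{cases}e^{-|t|},&N=1,\\ t^ne^{n(1-t)},&N\ge2,\end{cases}
$$
where the integral is over $\R$ or $(0,\infty)$, respectively. Note that $0\le\varphi\le1$. The weight for $N\ge2$ is the one used by Bronsard and Kohn \cite{bk} for radial parabolic solutions. We put
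$$
M(u)=\limsup_{R\to\infty}\,\sup_yH_R(y).
$$
Let $\A_k$ be the set of axially symmetric waves with $M(u)\le(2k+\frac12)\sigma$ if $N=1$, and with $M(u)\le(k+\frac14)\sigma$ if $N\ge2$. The goal of this section is the following result.

\begin{proposition}\label{exist}
Given $k$ points of $\R^{N+1}$, some $u\in\A_k$ vanishes at all of them. Given $m$ points of $\R^2$, some planar wave with $M(u)\le(m+\frac12)\sigma$ vanishes at all of them.
\end{proposition}

The proof relies on a monotonicity formula.

\begin{lemma}\label{mono}
For $y>y_0$ let $R(y)=(y-y_0)^2$ if $N=1$, and $R(y)=\sqrt{2a(y-y_0)}$ if $N\ge2$. Let $u=u(r,y)$ solve \eqref{tw} for $y'\le y\le y''$, with $|u|\le 1$ and bounded first and second derivatives, where $y'>y_0$ and $R(y')\ge1$. Then, with $D=u_y+\frac aRu_r$,
$$
H_{R(y')}(y')+\frac c2\int_{y'}^{y''}\!\!\int\varphi\Big(\frac rR\Big) D^2\,dr\,dy\le H_{R(y'')}(y'')+\frac{C}{\sqrt{R(y')}} ,
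$$
where $C$ depends only on $N$, $c$ and $\sup|\nabla u|$.
\end{lemma}

\begin{proof}
Write $t=r/R$ and $H=H_{R(y)}(y)$. If $N=1$, then \eqref{stress} gives
$$
H'=\int\varphi\Big(cu_y^2+\frac{\sgn x}Ru_xu_y+\frac{2|t|}{\sqrt R}\,h\Big)dx .
$$
We use $2h\ge-u_y^2$, the bound $|t|R^{-1/2}\le\frac c4+Ct^4R^{-2}$ and Young's inequality. Since $\int\varphi\,(1+t^4)dx\le CR$, we get $H'\ge\frac c2\int\varphi u_y^2-C/R$.

If $N\ge2$, let $v=R'=a/R$ and $\kappa=na/R^2$. The function $\phi(r,y)=\varphi(r/R)$ vanishes at $r=0$ and satisfies
$$
\phi_r=\Big(\frac nr-cv\Big)\phi,\qquad \phi_y=\kappa(t-1)\phi,\qquad \phi_y+v\phi_r=\kappa\frac{(t-1)^2}t\phi .
$$
Multiplying the identities \eqref{stress} by $\phi$ and $v\phi$ and adding, we find
$$
H'=\int\phi\Big(cD^2+\kappa\frac{(t-1)^2}t\,e-\kappa(t-1)u_yD-v'u_r(D-vu_r)\Big)dr .
$$
Here $\kappa^2+|v'|^2+|vv'|\le CR^{-4}$. Hence $H'\ge\frac c2\int\phi D^2-CR^{-3}$. In both cases the result follows by integration.
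\end{proof}

For a wave, letting $y''\to\infty$ gives
\begin{equation}\label{HM}
H_R(y)\le M(u)+CR^{-1/2}\qquad\hbox{for all } y\in\R,\ R\ge1 .
\end{equation}
Thus $M$ is lower semicontinuous, and $\A_k$ is closed under vertical translations and limits. If $N=1$, then $h\ge0$ yields $M(u)=\sup_y\int h\,dx$. If this number is finite, the lemma with $R\to\infty$ bounds $\iint u_y^2$ on strips of unit height. Since $e=h+u_y^2$, \eqref{mean} shows that $u$ has finite energy.

\begin{proof}[Proof of Proposition \ref{exist}]
\textbf{Step 1.} We choose boundary data, using the polynomial sweepouts of \cite{gg}. For $b\in S^k$ let $p_b(s)=\sum_{j=0}^kb_js^j$. For $s\in\R$ let $d_b(s)\in[0,\infty]$ be the distance from $s$ to the set of complex roots of $p_b$, and put
$$
g_b^0(s)=\sgn p_b(s)\; w(d_b(s)).
$$
This function is continuous in $(b,s)$, odd in $b$ and Lipschitz in $s$. Moreover
$$
\tfrac12|(g_b^0)'|^2+F(g_b^0)\le w'(d_b)^2\le\sum_{p_b(\zeta)=0}w'(s-\operatorname{Re}\zeta)^2 .
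$$
So its energy is at most $k\sigma$, and in the same way its total variation is at most $2k$. Let $g_b$ be an even mollification of $g_b^0(|r|)$ at a small fixed scale $\delta$. Mollification does not increase the Dirichlet energy and changes the potential energy by $O(k\delta)$. We can thus assume that the energy of $g_b$ on $(0,\infty)$ is at most $(k+\frac14)\sigma$.

\textbf{Step 2.} We solve the equation in a half-space $\{y\le L\}$ containing the given points. Let $X$ be the Banach space of continuous axially symmetric functions there with finite norm $\sup|u|/(1+|x|+|y|)$. Let $\hat u$ be the truncation of $u$ to $[-1,1]$, and let $\mathcal K(b,u)$ be the bounded solution $U$ of
$$
-\LL U+2U=f(\hat u)+2\hat u\quad\hbox{in }\{y<L\},\qquad U(x,L)=g_b(|x|).
$$
The right-hand side lies in $[-2,2]$, so $|U|\le1$. By elliptic estimates $\mathcal K$ is continuous and has relatively compact range in $X$. It is odd in $(b,u)$.

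Let ${\rm ev}:X\to\R^k$ be evaluation at the given points. On $\Omega=\{|b|<1\}\times\{\|u\|<2\}\subset\R^{k+1}\times X$ consider
$$
(b,u)\longmapsto\big(({\rm ev}(u),0),\ u-|b|\,\mathcal K(b/|b|,u)\big).
$$
This is an odd compact perturbation of the identity, and its image contains no neighborhood of zero. By Borsuk's theorem (\cite[\S8]{de}: such a map has odd degree if it does not vanish on $\partial\Omega$), it has a zero on $\partial\Omega$. At this zero $\|u\|\le1$, so $|b|=1$. We obtain a solution $u_L$ of \eqref{tw} in $\{y<L\}$ with $|u_L|\le1$, boundary value $g_b$ and ${\rm ev}(u_L)=0$. Its derivatives are bounded independently of $L$.

\textbf{Step 3.} On $y=L$ we have
$$h-\frac aRu_ru_y\le\frac12\Big(1+\frac{a^2}{R^2}\Big)(g_b')^2+F(g_b).$$
Fix $y$ and $R$, apply Lemma \ref{mono} between $y$ and $L$, and let $L\to\infty$. A limit $u$ of $u_L$ satisfies $H_R(y)\le(k+\frac14)\sigma+CR^{-1/2}$ if $N\ge2$. If $N=1$ the same holds with $(2k+\frac12)\sigma$. Hence $u\in\A_k$.

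The second statement is proved in the same way, with polynomials of degree at most $m$ and without the reflection.
\end{proof}

\section{The number of layers in the plane}

In this section we prove the following result. An analogue for the parabolic equation on the line is \cite[Theorem 2.7]{ww}.

\begin{proposition}\label{planar}
A planar wave of finite energy has finitely many layers as $y\to\pm\infty$, say $m_\pm$. The function $\int h\,dx$ is nondecreasing in $y$, with limits $m_\pm\sigma$. Either $m_+>m_-$, or $u$ is $\pm1$ or a translate of $\pm w(x)$.
\end{proposition}

We state the main step in a form that also applies far from the axis when $N\ge2$.

\begin{lemma}\label{quant}
Let $u_i$ be waves and let $I_i\subset J_i$ be intervals with $\dist(I_i,\partial J_i)\to\infty$, and with $\inf J_i\to\infty$ if $N\ge2$. Assume that
$$
\sup_y\int_{J_i}e(u_i)\,dr\le C,\qquad \int_{y_i-1}^{y_i+1}\int_{J_i}(\partial_yu_i)^2\to0 .
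$$
Then every limit of translates of $u_i$ centered in $I_i\times\{y_i\}$ is $\pm1$ or a translate of $\pm w(r)$. Moreover, if $0\le\chi_i\le1$ is supported in $I_i$ and $\|\chi_i'\|_\infty\to0$, then at height $y_i$
$$
\int\chi_i\,h(u_i)\,dr-\sigma\sum_{u_i(r,y_i)=0}\chi_i(r)\to0,\qquad \int_{I_i}|\tau(u_i)|\,dr\to0 .
$$
\end{lemma}

\begin{proof}
A limit $U$ is a planar wave of finite energy with $U_y=0$ on a strip, hence everywhere by unique continuation. The solutions of $U''+f(U)=0$ with finite energy are $\pm1$ and the translates of $\pm w$.

It follows that the zeros of $u_i(\cdot,y_i)$ near $I_i$ are bounded in number and diverge from each other. For fixed $K$ and large $i$, every point of $I_i\times\{y_i\}$ within distance $K$ of $\Gamma(u_i)$ is within distance $K+3$ of one of these zeros. By \eqref{mean}, the remaining points carry energy at most $CK^2e^{-\gamma_0K}$. For the profile $w$ we have $h=(w')^2$ and $\tau=0$. We conclude by letting $i\to\infty$ and then $K\to\infty$.
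\end{proof}

\begin{proof}[Proof of Proposition \ref{planar}]
Integration of \eqref{stress} gives the Hamiltonian identity $(\int h\,dx)'=c\int u_y^2\,dx$, as in \cite{gui}. So $\int h\,dx$ has limits at $\pm\infty$ and $u_y\in L^2(\R^2)$. Lemma \ref{quant} applies with $I_i=J_i=\R$ and $\chi_i=1$ along any sequence $y_i\to\pm\infty$. It shows that for large $|y|$ all zeros are simple, that their number times $\sigma$ is the corresponding limit, and that \eqref{z} holds. If $m_+=m_-$, then $u_y\equiv0$.
\end{proof}

In particular $m_+\ge1$ unless $u=\pm1$. Finite energy also implies that $\Gamma$ is bounded in each horizontal strip. Hence $u(\pm\infty,y)$ is independent of $y$, and $m_+\equiv m_-$ modulo $2$.

\section{The linear problem and the motion of the layers}

In this section $u$ is either a planar wave of finite energy, or a wave with $N\ge2$ such that $\Gamma\cap\{y\le Y\}$ is bounded for every $Y$. We assume that $u$ has $m$ layers as $y\to+\infty$, with $m\ge2$ if $N=1$ and $m\ge1$ if $N\ge2$. For $N=1$ everything below holds equally as $y\to-\infty$. We set
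$$
E_j=e^{-\sqrt2(\xi_{j+1}-\xi_j)},\qquad E_0=E_m=0,\qquad \Lambda=\frac n{\xi_1}+\sum_jE_j ,
$$
where terms containing $n$ are omitted if $N=1$.

\begin{proposition}\label{motion}
As $y\to+\infty$ we have $|u-z|+|u_r-z_r|+|u_y|\le C\Lambda$ and
\begin{equation}\label{law}
c\,\xi_j'=\frac n{\xi_j}+\beta(E_{j-1}-E_j)+o(\Lambda).
\end{equation}
Moreover, $u_y+\xi_j'u_r=o(\Lambda)$ at bounded distance from $\xi_j$.
\end{proposition}

The proof uses a Liouville property. Fix $0<\gamma<\min(c,\gamma_0/2)$.

\begin{lemma}\label{liou}
Let $|v|\le Ce^{\gamma|y|}$. If $\LL v=2v$ in $\R^{N+1}$, then $v=0$. If $v_{xx}+v_{yy}+cv_y+f'(w(x))v=0$ in $\R^2$, then $v$ is a constant multiple of $w'(x)$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{mp}. In the second case, \eqref{mp} shows that $|v|\le Ce^{-(\gamma_0-\gamma)|x|+\gamma|y|}$. The function $\alpha(y)=\sigma^{-1}\int vw'dx$ solves $\alpha''+c\alpha'=0$, and it is constant because $\gamma<c$.

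The operator $-\partial_x^2-f'(w)$ has spectrum $\{0,\frac32\}\cup[2,\infty)$ and kernel spanned by $w'$. Hence $\omega(y)=\int(v-\alpha w')^2dx$ satisfies $\omega''+c\omega'\ge3\omega$. Since $\omega\le Ce^{2\gamma|y|}$, \eqref{mp} gives $\omega=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{motion}]
By \eqref{z}, $\xi_j'\to0$, and so $\Lambda'=o(\Lambda)$. The set $\Gamma$ lies in a bounded neighborhood of the layers at $y\to\pm\infty$, which are Lipschitz graphs. Therefore \eqref{decay} shows that $1-|u|$ and the derivatives of $u$ decay exponentially in $\min_j|r-\xi_j(y)|$, uniformly in $y$. In particular $nu_r/r=O(\Lambda)$.

Let $V(y)=\sup_r(|u_y|+|u_{yy}|)$, which tends to zero. Let $I_j$ be the interval of points $r$ whose nearest zero is $\xi_j$.

\textbf{Step 1.} We claim that $\psi=u-z$ satisfies
\begin{equation}\label{psi}
|\psi|+|\psi_r|\le C(V+\Lambda).
\end{equation}
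On $I_j$ write $z=\pm w(r-\xi_j)+g$, and let $G=e^{-\sqrt2(r-\xi_{j-1})}+e^{-\sqrt2(\xi_{j+1}-r)}$. Then $g=O(G)$ and $g_{rr}=2g+O(G^2)$, so that
$$
z_{rr}+f(z)=3\big(1-w(r-\xi_j)^2\big)g+O(G^2)=O(\Lambda).
$$
Thus for each $y$
$$
\psi_{rr}+(f'(z)+o(1))\psi=O(V+\Lambda),\qquad \psi(\xi_j)=O(\Lambda),
$$
and $\psi_r(0)=O(\Lambda)$ if $N\ge2$.

Suppose that $\|\psi\|_\infty/(V+\Lambda)\to\infty$ along a sequence of heights. We normalize $\psi$ and center it near a point of almost maximum. The limit is a nonzero bounded solution either of $\psi''=2\psi$ on $\R$ (after even reflection, if necessary), or of $\psi''+f'(w)\psi=0$ with $\psi(0)=0$. Neither exists. The bound for $\psi_r$ follows by interpolation.

\textbf{Step 2.} Let $T(u)=F(u)-\frac12u_r^2$. Multiplying \eqref{tw} by $u_r$ gives
$$
\int_{I_j}(u_{yy}+cu_y)u_r\,dr=\big[T(u)\big]_{\partial I_j}-\int_{I_j}\frac nru_r^2\,dr .
$$
At the midpoint of $\xi_j$ and $\xi_{j+1}$ we have $1-|z|=(4+o(1))\sqrt{E_j}$ and $z_r=o(\sqrt{E_j})$. By \eqref{psi}, $T(u)=16E_j+o(V+\Lambda)$ there. At infinity $T(u)=0$, and at $r=0$ it is $o(\Lambda)$ if $N\ge2$. Hence
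\begin{equation}\label{force}
-\frac1\sigma\int_{I_j}(u_{yy}+cu_y)u_r\,dr=\frac n{\xi_j}+\beta(E_{j-1}-E_j)+o(V+\Lambda).
\end{equation}

\textbf{Step 3.} We show that $V\le C\Lambda$. Choose $Y$ with $|\Lambda'|\le\gamma\Lambda$ for $y\ge Y$, and suppose that $V(\bar y_i)/\Lambda(\bar y_i)\to\infty$. Let $y_i$ maximize $V(y)e^{-\gamma|y-\bar y_i|}$ on $[Y,\infty)$. Then $V(y_i)/\Lambda(y_i)\to\infty$, so $y_i\to\infty$. Also $V(y)\le V(y_i)e^{\gamma|y-y_i|}$ for $y\ge Y$.

The functions $v_i=u_y/V(y_i)$ solve $\LL v_i+f'(u)v_i=0$. By Lemma \ref{liou}, their limits centered at height $y_i$ and far from the layers vanish. Their limit centered at $(\xi_j(y_i),y_i)$ is $-\alpha_jU_r$, where $U=\pm w$ is the limit of $u$. Dividing \eqref{force} by $V(y_i)$ gives $c\alpha_j=0$. So all the limits vanish, which contradicts the definition of $V(y_i)$.

\textbf{Step 4.} For any $y_i\to\infty$, the same argument now applies to $u_y/\Lambda(y_i)$. Its limit at the $j$-th layer is $-\alpha_jU_r$. Since $u_y=-\xi_j'u_r$ on the layer, $\alpha_j=\lim\xi_j'(y_i)/\Lambda(y_i)$. This is the last assertion of the proposition, and \eqref{force} gives \eqref{law}.
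\end{proof}

As a consequence, a symmetric wave with a single front at infinity is monotone. This is the only information on the tips that we shall need.

\begin{lemma}\label{one}
Let $u$ be an axially symmetric wave, of finite energy if $N=1$, such that $\Gamma\cap\{y\le Y\}$ is bounded for every $Y$. Assume that it has exactly one layer in $r>0$ as $y\to+\infty$. Then $u_y$ never vanishes, and $\{u=0\}$ is a graph over $\R^N$.
\end{lemma}

\begin{proof}
We may assume that $u\to-1$ as $y\to-\infty$. Then $u\to1$ locally uniformly as $y\to+\infty$. By \eqref{law}, the layer in $r>0$ satisfies $\xi'\ge\Lambda/C$. Proposition \ref{motion} then gives $Y$ such that $u_y>0$ on $\Gamma\cap\{y\ge Y\}$.

We use the sliding method \cite{bn}. The set $Q=\{y\le Y,\ u\ge-\frac9{10}\}$ is compact. For $s>0$ let $\omega_s=u(x,y)-u(x,y+s)$. At a point outside $Q$ where $\omega_s>0$, the open interval between $u(x,y+s)$ and $u(x,y)$ misses $[-\frac9{10},\frac9{10}]$. This is clear if $y\le Y$. If $y\ge Y$, it holds because $u$ cannot decrease through such a level. Since $f'\le-1$ on that interval, $\LL\omega_s\ge\omega_s$ at the point. By \eqref{mp}, if $\omega_s\le0$ on $Q$, then $\omega_s\le0$ everywhere.

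For large $s$ we have $\omega_s<0$ on $Q$. If $s>0$ and $\omega_s\le0$, then $\omega_s<0$ by the strong maximum principle, as $u$ is not periodic. The inequality on $Q$ then persists for nearby $s$. Hence $\omega_s\le0$ for all $s>0$. So $u_y\ge0$, and then $u_y>0$.
\end{proof}

\section{The Toda system}

In this section $N=1$, and we prove Theorem \ref{t2}. Let $\mathbf C$ be the positive definite tridiagonal matrix of order $m-1$ with $2$ on the diagonal and $-1$ next to it. The vector $p^*_j=\frac12j(m-j)$ satisfies $(\mathbf Cp^*)_j=1$. By \eqref{law}, the gaps $d_j=\xi_{j+1}-\xi_j$ satisfy
\begin{equation}\label{gaps}
c\,d'=\beta\,\mathbf CE+o(\Lambda).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t2}]
\textbf{Step 1.} Suppose that $m_-\ge2$. Then \eqref{gaps} holds as $y\to-\infty$ and gives $c\,(p^*\cdot d)'=(\beta+o(1))\Lambda>0$. This is incompatible with $d_j\to+\infty$ as $y\to-\infty$. Thus $m_-\le1$, and parity determines $m_-$. If $m=m_+\le1$, then $m_+=m_-$, so $u$ is independent of $y$ and (i) holds. From now on $m\ge2$.

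\textbf{Step 2.} Let $p_j=24\,yE_j/c$ and $s=\log y$. Then \eqref{gaps} becomes
$$
\frac{dp_j}{ds}=p_j\big(1-(\mathbf Cp)_j+o(|p|)\big).
$$
Volterra's function $\mathcal V=\sum_j(p_j-p_j^*\log p_j)$ is proper on the open positive orthant and has its only minimum at $p^*$. It satisfies
$$
\frac{d\mathcal V}{ds}=-(p-p^*)\cdot\mathbf C(p-p^*)+o(|p|\,|p-p^*|)\le-\frac1C|p-p^*|^2+o(1).
$$
For each $\delta>0$ this derivative is eventually bounded above by a negative constant wherever $\mathcal V\ge\min\mathcal V+\delta$. Hence $p\to p^*$, that is, $d_j=\xi^0_{j+1}-\xi_j^0+o(1)$.

\textbf{Step 3.} It remains to show that $\sum_j\xi_j$ converges. We now know that $\Lambda=O(1/y)$, so $\xi_j=O(\log y)$. By \eqref{stress}, the bounded function $\int u_xu_y\,dx$ is a multiple of $e^{-cy}$, so it vanishes. Using \eqref{stress} again,
$$
\frac d{dy}\int xh\,dx=c\int xu_y^2\,dx .
$$
Proposition \ref{motion} gives $u_y=O(1/y)$ and $h=\sum_jw'(x-\xi_j)^2+O(y^{-1/2})$. We use these bounds for $|x|\le C_1\log y$, with $C_1$ large, and exponential decay elsewhere. The right-hand side above is then $O(y^{-2}\log^2y)$, while $\int xh\,dx=\sigma\sum_j\xi_j+o(1)$. This proves (i).

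\textbf{Step 4.} Consider a sequence of $m$-tuples of points on $y=0$ whose mutual distances tend to infinity. Let $u_i$ be the waves given by Proposition \ref{exist}. They have finite energy, and $m_+(u_i)\le m$.

The limits centered at the $m$ points are waves of finite energy that have a zero. Each of them has $m_+\ge1$. Since $h\ge0$, at a large fixed height we get $\int h(u_i)\,dx>(m-\frac12)\sigma$ for large $i$. So $m_+(u_i)=m$.

The same argument shows that all zeros of $u_i(\cdot,0)$ stay at bounded distance from the given points, since otherwise $m_+(u_i)>m$. If $m\ge3$ and the consecutive distances are $i,\dots,i,2i$, the zero set therefore has no vertical axis of symmetry for large $i$.
\end{proof}

\section{The axially symmetric problem}

We fix $k$ and study the class $\A_k$. A zero $(r_*,y_*)$ of a wave is called \emph{regular} if $u$ differs from $\pm w(r-r_*)$ by less than $\varepsilon$ in $C^1$ on the closed disc of radius $K$ around it. We fix $K$ large and then $\varepsilon$ small. In this way regular zeros on a horizontal line are simple, are at least $K$ apart, and satisfy
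\begin{equation}\label{reg}
\int_{|r-r_*|<K/2}h(r,y_*)\,dr\ge\Big(1-\frac1{8k+8}\Big)\sigma .
\end{equation}
Regularity is an open condition. The layers of a wave consist of regular zeros when $|y|$ is large.

The main goal of this section is the following result.

\begin{proposition}\label{axial}
There is $r_0$ such that every $u\in\A_k$ has these properties.

{\rm(a)} Each horizontal line contains at most $k$ regular zeros with $r\ge r_0$.

{\rm(b)} The set $\Gamma\cap\{y\le Y\}$ is bounded for every $Y$.

{\rm(c)} The set $\Gamma\cap\{|r|\le Y\}$ is bounded for every $Y$, and $\Gamma$ is unbounded unless $u=\pm1$.
\end{proposition}

If $N=1$, (a) follows with $r_0=K$ from \eqref{reg} and $h\ge0$. An even wave has an even number of layers, so (b) and (c) follow from Theorem \ref{t2} and Proposition \ref{planar}. In the rest of this section $N\ge2$.

Let $u\in\A_k$. Since $|H_1|\le C$, Lemma \ref{mono} and \eqref{HM} give $\iint_{R\ge1}\varphi D^2\le C$ along each parabola $R(y)$. Furthermore,
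$$
e\le2\Big(h-\frac aRu_ru_y\Big)+2D^2,\qquad u_y^2\le2D^2+\frac{4a^2}{R^2}\,e .
$$
Together with \eqref{mean}, this shows that for every $\lambda>1$, all large $\rho$ and all $y_*$,
\begin{equation}\label{ann}
\sup_y\int_{\rho/\lambda}^{\lambda\rho}e\,dr+\int_{y_*}^{y_*+\lambda\rho^2}\!\int_{\rho/\lambda}^{\lambda\rho}u_y^2\,dr\,dy\le C(\lambda).
\end{equation}
In particular, limits centered at points with $r\to\infty$ are planar waves of finite energy.

Layers at very different distances from the axis are not counted by a single functional $H_R$. The next lemma carries them upwards, along parabolas, until their radii are comparable.

\begin{lemma}\label{step}
For each $\eta\in(0,\frac12)$ there is $r_0\ge2$ with the following property. Let $u\in\A_k$ have regular zeros $r_0\le r_1<\dots<r_j$ at height $y_*$, where $j\le k+1$, and let $r_0\le T\le r_1^2$. Then at some height $y'\in[y_*+T-r_0,y_*+T]$ it has $j$ regular zeros $r$ with
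$$
(1-\eta)r_1^2+2aT\le r^2\le(1+\eta)r_j^2+2aT .
$$
\end{lemma}

\begin{proof}
Consider a sequence of counterexamples with $r_0\to\infty$ and $y_*=0$. Passing to a subsequence, we split the radii into groups so that ratios converge within a group and diverge between groups.

Take one group, with $j'$ elements, smallest radius $\rho$ and largest radius $\rho'$, and let $\theta=\lim(\rho'/\rho)^2$. Choose a smooth $\Psi$ with values in $[0,1]$, equal to $1$ near $[1,\theta]$ and supported in $(1-\frac\eta2,(1+\frac\eta2)\theta)$. For $y\ge 0$ set
$$
\chi=\Psi\Big(\frac{r^2-2ay}{\rho^2}\Big),\qquad \zeta=\frac ar\chi+\frac1c\chi_r .
$$
Then $\chi_y=-\frac ar\chi_r$. Multiplying the identities \eqref{stress} by $\chi$ and $\zeta$ and adding, we obtain
\begin{multline}\label{transport}
\frac d{dy}\int(\chi h-\zeta u_ru_y)\,dr\\
=\int\Big[c\chi\Big(u_y+\frac aru_r\Big)^2+\chi_y(\tau-u_y^2)+\zeta_r\tau-\zeta_yu_ru_y\Big]dr .
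\end{multline}
For $0\le y\le\rho^2$ the integrands are supported in an interval $I=[\rho/\lambda,\lambda\rho]$ with $\lambda$ fixed. Also
$$\zeta=O(\rho^{-1}),\qquad |\chi_y|+|\zeta_r|=O(\rho^{-2}),\qquad \zeta_y=O(\rho^{-3}).$$

Let $J=[\rho/2\lambda,2\lambda\rho]$. By \eqref{ann}, the set of $y\in[0,\rho^2]$ with $\int_{y-1}^{y+1}\int_Ju_y^2>1/\rho$ has measure $O(\rho)$. Outside this set, $\int_I|\tau|\,dr\to0$ uniformly, by Lemma \ref{quant}. Hence the integral of $|\tau|$ over $I\times[0,\rho^2]$ is $o(\rho^2)$. It follows from \eqref{transport}, \eqref{ann}, \eqref{reg} and $h\ge0$ that
$$
\int\chi h\,dr\ge\Big(j'-\frac18\Big)\sigma-o(1)\qquad\hbox{at all heights } 0\le y\le\rho^2 .
$$

Since $r_0\to\infty$, \eqref{ann} allows us to choose $y'\in[T-r_0,T]$ such that $\int_{y'-1}^{y'+1}\int_Ju_y^2\to0$ for all groups at once. By Lemma \ref{quant}, the support of $\chi(\cdot,y')$ then contains at least $j'$ regular zeros. The supports belonging to different groups are disjoint, and they lie in the required range because $r_0=o(r_1^2)$. This is a contradiction.
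\end{proof}

\begin{proof}[Proof of Proposition \ref{axial}]
\textbf{Step 1.} We prove (a). Let $\eta<\min(a,\frac12)$. Starting from $j\le k+1$ regular zeros with $r\ge r_0$, we apply Lemma \ref{step} repeatedly with $T=r_1^2$. At each step $r_1^2$ is multiplied by at least $1+2a-\eta$, and the ratio $q=r_j^2/r_1^2$ is replaced by at most
$$\frac{(1+\eta)q+2a}{1+2a-\eta}.$$
Therefore
\begin{equation}\label{ratio}
r_1\to\infty,\qquad \limsup q\le\frac a{a-\eta}.
\end{equation}
We evaluate $H_R$ at these heights, with $R=r_1$. By \eqref{modica}, $h-\frac aRu_ru_y\ge-CR^{-2}$ everywhere. Since $\varphi(1)=1$, \eqref{reg} gives $M(u)\ge(1-C\eta)(j-\frac18)\sigma$. For small $\eta$ this excludes $j=k+1$. We fix such an $\eta$ and the corresponding $r_0$.

We can also stop the iteration near any given height, by taking a shorter last step. This gives the following statement.
\begin{itemize}
\item[$(*)$] If there are $j$ regular zeros with $r\ge r_0$ at height $y_*$, and $y''\ge y_*$, then at some height $y'\in[y''-r_0,y'']$ there are $j$ regular zeros with $r^2\ge\frac a2(y'-y_*)$.
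\end{itemize}

\textbf{Step 2.} The set $\Gamma$ is bounded in each horizontal strip. Otherwise we find $k+1$ sequences of points of $\Gamma$ in the strip that diverge from the axis and from each other. The limit along each of them is a planar wave with $m_+\ge1$. This produces $k+1$ regular zeros at a common height, against (a).

\textbf{Step 3.} If $u\ne\pm1$, then $r$ is unbounded on $\Gamma$. Suppose that it is bounded. By \eqref{decay} and \eqref{stress}, the function $G(y)=\int hr^ndr$ is bounded, and $G'=c\int u_y^2r^ndr$. So the limits of $u$ as $y\to\pm\infty$ are radial solutions $U(r)$ that tend to $\pm1$. For these, $\frac12U_r^2-F(U)$ has derivative $-\frac nrU_r^2$, is nonpositive at $r=0$ and vanishes at infinity. Hence $U=\pm1$. Then $G(\pm\infty)=0$, so $u_y\equiv0$ and $u=\pm1$.

Taking a planar limit along points of $\Gamma$ with $r\to\infty$, we see that every $u\in\A_k\setminus\{\pm1\}$ has an arc of regular zeros in $\{r>r_0\}$ that covers a closed interval of heights of length $r_0$.

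\textbf{Step 4.} We prove (b). Suppose that $\Gamma$ contains points with $y\to-\infty$. The limit along them is a planar wave or an element of $\A_k$, and it is not $\pm1$. In both cases $u$ has regular zeros with $r\ge r_0$ at heights tending to $-\infty$. By $(*)$ it has zeros with $r\to\infty$ in the strip $-r_0\le y\le0$. This contradicts Step 2.

\textbf{Step 5.} We prove the first part of (c); the second is Step 3. Suppose that $\Gamma$ contains points with $r$ bounded and $y\to+\infty$. Apply Step 3 to the limit along them. We find intervals of heights of length $r_0$, tending to $+\infty$, at each height of which $u$ has a regular zero with $r_0<r\le C$.

If $u$ has $j\le k$ regular zeros with $r\ge r_0$ at some height, then by $(*)$ it has $j$ regular zeros with $r>C$ at a height in one of these intervals. So it has $j+1$ regular zeros there. By induction this contradicts (a).
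\end{proof}

\section{The count of the fronts}

Let $N\ge1$ and $u\in\A_k$. A height $y$ is \emph{good} if all zeros of $u(\cdot,y)$ in $r\ge0$ are regular and satisfy $r>r_0$, and \emph{bad} otherwise. At a good height we denote the number of these zeros by $\nu(y)$. By Proposition \ref{axial}, the good heights form an open set, $\nu$ is locally constant on it, and $\nu\le k$.

We first complete the description of $\A_k$.

\begin{proposition}\label{ends}
Every $u\in\A_k\setminus\{\pm1\}$ has, as $y\to+\infty$, a finite number $\mu(u)\ge1$ of layers in $r>0$. If $N\ge2$, they satisfy $\xi_j^2/y\to2a$.
\end{proposition}

For $N=1$ this is already known. We set $\mu(\pm1)=0$.

Let $u_i\in\A_k$ and $b_i\in\R$. Along a subsequence, the limit $U_0\in\A_k$ centered at $(0,b_i)$ exists. Choose a maximal family of sequences $r_i^\alpha\to\infty$, diverging from each other, such that the limits $U_\alpha$ centered at $(r_i^\alpha,b_i)$ are not $\pm1$. There are at most $k$ of them, by Proposition \ref{axial}(a). By maximality, in each strip $|y-b_i|\le Y$ the set $\Gamma(u_i)$ stays at bounded distance from the axis and the lines $r=r_i^\alpha$.

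Suppose that $U_0=\pm1$ or that $U_0$ satisfies Proposition \ref{ends}. Then there is $Y$ such that, for every $Y'>Y$ and all large $i$, the heights with $Y\le|y-b_i|\le Y'$ are good for $u_i$, and
\begin{equation}\label{jump}
\nu(b_i+Y)-\nu(b_i-Y)=\mu(U_0)+\sum_\alpha\big(m_+(U_\alpha)-m_-(U_\alpha)\big).
\end{equation}
We call this integer the \emph{jump} at $b_i$. All its terms are nonnegative. If it is zero, then $U_0=\pm1$ and every $U_\alpha$ is a translate of $\pm w$, so $b_i$ is good for large $i$.

\begin{lemma}\label{count}
Let $u_i\in\A_k$ and $z_i\in\R$. Assume that every limit of $u_i$ centered on the axis at heights at least $z_i$ is $\pm1$ or satisfies Proposition \ref{ends}. Then, along a subsequence, there are $Y>0$ and $l\le k$ mutually diverging sequences $b_i^1<\dots<b_i^l$ such that every bad height $y\ge z_i$ is within distance $Y$ of one of them. Their jumps are positive and have sum at most $k$.
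\end{lemma}

\begin{proof}
Let $b_i^1$ be the first bad height in $[z_i,\infty)$. Given $b_i^s$, with its number $Y=Y_s$ from \eqref{jump}, let $b_i^{s+1}$ be the first bad height above $b_i^s+Y_s$. We pass to subsequences as needed and stop when no such height exists.

We have $b_i^{s+1}-b_i^s\to\infty$, and all heights between $b_i^s+Y_s$ and $b_i^{s+1}-Y_{s+1}$ are good. So $\nu$ is constant there, and the jumps add up. Each is at least one, and $0\le\nu\le k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ends}]
Apply Lemma \ref{count} with $u_i=u$ and $z_i=i$. Its hypothesis holds because, by Proposition \ref{axial}(c), all the limits on the axis are $\pm1$. Thus all large heights are good, and $\nu$ is eventually a constant $\mu$.

By \eqref{jump}, every limit along $y\to+\infty$ is then $\pm1$ or a translate of $\pm w$. So $u$ has $\mu$ layers in $r>0$. Proposition \ref{axial}(b) and (c) give $\mu\ge1$.

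Let $N\ge2$ and let $\eta$ be arbitrarily small. We iterate Lemma \ref{step} with $j=\mu$ and $T=\xi_1^2$, starting at a large height. By \eqref{ratio}, each step eventually raises $y$ by $(1+o(1))T$ and $\xi_1^2$ by $(2a+O(\eta))T$. Hence $\xi_j^2/y=2a+O(\eta)$ at the late heights of the iteration. The lemma with $T<\xi_1^2$, together with $\xi_j'\to0$, gives the same estimate at the intermediate heights.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Proposition \ref{exist} there is $u\in\A_k$ that vanishes at the points $(0,y_j)$. We claim that every such $u$ has the required properties if $\ell$ is large. Otherwise we take counterexamples $u_i$ with $\ell\to\infty$. We apply Lemma \ref{count}, with $z_i$ below all zeros of $u_i$. Its hypothesis holds by Proposition \ref{ends}.

The $k$ prescribed heights are bad and diverge from each other. Hence $l=k$, each $b_i^j$ stays at bounded distance from $y_j$, and each jump equals one. The limit $U_0$ at $b_i^j$ has a zero, so $\mu(U_0)\ge1$. By \eqref{jump}, $\mu(U_0)=1$ and all the other limits $U_\alpha$ are translates of $\pm w$.

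By Lemma \ref{one}, $\partial_yU_0\ne0$ and $\{U_0=0\}$ is a graph over $\R^N$. Take $Y$ large and then $i$ large. In the slab $|y-b_i^j|\le Y$, the gradient of $u_i$ does not vanish on its zero set. In the half-plane $r\ge0$, this part of the zero set consists of one arc from $(0,y_j)$ to the top of the slab, and of almost vertical arcs that cross the slab. Outside the $k$ slabs all heights are good, so there the zeros form disjoint smooth graphs over $y$.

The zero set in the half-plane is therefore the union of $k$ disjoint curves. The $j$-th starts at $(0,y_j)$, does not return to the axis, and goes to $y=+\infty$. Rotating these curves gives (i), and $\mu(u_i)=k$. Now (ii) follows from Proposition \ref{ends}. Statement (iii) follows from Theorem \ref{t2}, where $x_0=0$ by evenness. So $u_i$ is not a counterexample for large $i$, and the proof is complete.
\end{proof}

\end{document}
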